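\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}^2_+}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Overtaking collisions of Lamb dipoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Euler flow in which a Lamb dipole catches up with a slower one on the same axis. Suppose that the ratio $\eta$ of the speeds is small and that the circulation of the faster dipole is at most comparable to that of the slower one. We prove that the faster dipole passes through the slower one and that both remain close to Lamb dipoles for all time, uniformly in the initial distance, which may be infinite. The relative defect left by the collision lies between $c\eta^{3/2}/|\log\eta|$ and $C\eta$. We also prove, with no restriction on the radii or the speeds, that an overtaking collision is never elastic. The proofs rest on a monotonicity formula that is uniform in the two scales, and on a virial estimate which forces a dipole that loses impulse to shed vorticity.
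\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lamb dipoles}

A planar ideal flow whose vorticity is odd in $x_2$ is governed by the Euler equations in the half plane $\Rp$,
\begin{equation}\label{Euler}
\partial_t\zeta+u\cdot\nabla\zeta=0,\qquad u=u[\zeta]=\nabla^\perp G\zeta,\qquad \nabla^\perp=(\partial_2,-\partial_1),
\end{equation}
where $G$ is the inverse of the Dirichlet Laplacian $-\Delta$. By a solution we mean a Yudovich solution with $0\le\zeta\in L^1\cap L^\infty$ and $x_2\zeta\in L^1$. It is global, is transported by an area-preserving flow, and conserves the energy, the enstrophy and the impulse
\[
E[\zeta]=\frac12\int\zeta\,G\zeta\,dx,\qquad Z[\zeta]=\int\zeta^2dx,\qquad P[\zeta]=\int x_2\zeta\,dx .
\]
We write $\tau_yf(x)=f(x_1-y,x_2)$, $\|\cdot\|_p=\|\cdot\|_{L^p(\Rp)}$, and $D=\{x\in\Rp:|x|<1\}$.

\begin{defn}[Lamb dipole]
Let $k=3.8317\cdots$ be the first positive zero of the Bessel function $J_1$. In polar coordinates, set
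\[
\Psi=b(r)\sin\theta,\qquad b(r)=-\frac{2J_1(kr)}{kJ_0(k)}\quad(r\le1),\qquad b(r)=\frac1r-r\quad(r\ge1),
\]
and $\omega_L=k^2\Psi_+$, where $\Psi_\pm=\max\{\pm\Psi,0\}$. The Lamb dipole of radius $a$ and speed $W$ is $\omega^{a,W}(x)=(W/a)\omega_L(x/a)$.
\end{defn}

One has $G\omega_L=\Psi+x_2$, and $\tau_{Wt}\omega^{a,W}$ solves \eqref{Euler}. Its circulation is proportional to $aW$, and
\[
E=\pi a^2W^2,\qquad Z=\pi k^2W^2,\qquad P=\pi a^2W .
\]
A single Lamb dipole is orbitally stable \cite{AC,ACJ}. So is a well separated train with the faster dipoles in front \cite{AJY}. In the opposite order the dipoles run into each other, and these theorems give no information on the outcome.

\begin{q}\label{Q}
What happens as $t\to\infty$ when a faster Lamb dipole starts behind a slower one? Can both survive, as solitons do? Can the collision be elastic?
\end{q}

\subsection{The statement of the main results}

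Let $a_1,a_2>0$ and $W_1>W_2>0$. We set
\[
\omega_j=\omega^{a_j,W_j},\qquad S(t)=\tau_{W_1t}\omega_1+\tau_{W_2t}\omega_2,\qquad \eta=\frac{W_2}{W_1},\qquad \e=\frac{a_1}{a_2}.
\]

\begin{defn}[Collision solution]
Let $t_0<0$ be such that the two terms of $S(t_0)$ have disjoint supports. The collision solution starting at $t_0$ is the solution with $\zeta(t_0)=S(t_0)$. A collision solution starting at $t_0=-\infty$ is any solution with $\|(1+x_2)(\zeta(t)-S(t))\|_1\to0$ as $t\to-\infty$.
\end{defn}

We write $\zeta=\zeta_1+\zeta_2$, where $\zeta_j$ is the vorticity carried by the particles that come from the $j$-th dipole; see Appendix \ref{AppB} when $t_0=-\infty$. Thus $\zeta_j$ is transported by $u$, is a rearrangement of $\omega_j$, and $\zeta_1\zeta_2=0$.

\begin{thm}[Passage]\label{T1}
For $K\ge2$ there are $\eta_0,c,C>0$, depending only on $K$, with the following property. Assume that
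\[
\eta\le\eta_0,\qquad a_1W_1\le Ka_2W_2,\qquad -\infty\le t_0\le-Ca_2/W_1,
\]
and let $\zeta$ be a collision solution starting at $t_0$.
\begin{itemize}
\item[(i)] (Survival) There are $C^1$ functions $q_1,q_2$ with $|q_j(0)|\le C\eta a_2$ such that for all $t\ge t_0$,
\begin{align}
\|\zeta_1(t)-\tau_{q_1(t)}\omega_1\|_2+|\dot q_1(t)-W_1|&\le C\eta\,W_1,\label{fast}\\
\|\zeta_2(t)-\tau_{q_2(t)}\omega_2\|_2+|\dot q_2(t)-W_2|&\le C\sqrt\e\,W_2.\label{slow}
\end{align}
\item[(ii)] (Defect) For all $t\ge0$, the wake $\mathcal W(t)=\{\zeta_1(t)>0\}\cap\{x_1<q_1(t)-3a_1\}$ has area at least $c\eta a_1^2$, and
\begin{equation}\label{defect}
\frac{c\,\eta^{3/2}}{|\log\eta|}\,W_1\le\inf_{y_1,y_2\in\R}\|\zeta(t)-\tau_{y_1}\omega_1-\tau_{y_2}\omega_2\|_2\le C\eta\,W_1 .
\end{equation}
\end{itemize}
\end{thm}

Here $\e\le K\eta$ and $\|\omega_j\|_2=k\sqrt\pi\,W_j$, so each dipole keeps its shape up to a small relative error. The faster one enters the core of the slower one, crosses it, and escapes in front. The theorem includes the case $a_1W_1=a_2W_2$, in which the two dipoles have the same circulation and the same energy. The order $\eta$ in \eqref{fast} is optimal, by \eqref{loss} below.

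The second result has no small parameter.

\begin{thm}[Inelasticity]\label{T2}
Let $a_1,a_2>0$ and $W_1>W_2>0$ be arbitrary. A collision solution starting at $-\infty$ exists. For every such solution, the support of $\zeta(t)$ is unbounded to the left at every time, and
\begin{equation}\label{inel}
\limsup_{t\to\infty}\|\zeta(t)\|_{L^2(\{x_1<\kappa t\})}>0\qquad\text{for every }\kappa>0 .
\end{equation}
In particular, $\zeta(t)$ is not asymptotic in $L^2$, as $t\to\infty$, to a finite sum of Lamb dipoles or of any other traveling waves of positive speed.
\end{thm}

These theorems settle the last two parts of Question \ref{Q}. They answer the first part only in the regime of Theorem \ref{T1}. We do not describe the outcome for dipoles of comparable speeds, nor the exact order of the defect in \eqref{defect}.

The closest earlier results are the following. Abe--Jeong--Yao \cite{AJY} treat trains without collisions, and a dipole escaping from a slower cloud behind it. Abe--Choi--Jeong--Qin \cite{ACJQ} remove the sign condition from the stability theorem; their result implies that a Lamb dipole persists after a possible collision with a much smaller one. The main point of \eqref{fast} is that the small dipole persists as well. Min \cite{Min} controls the symmetric head-on approach of two equal dipoles while they are far apart, and shows by an energy balance that the outgoing vorticity does not converge to Lamb dipoles. That obstruction is the initial interaction energy, which vanishes at infinite initial distance. To our knowledge, Theorem \ref{T1} is the first result that follows both Lamb dipoles through a collision and for all later times.

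\subsection{Research on collisions}

\subsubsection{Vortex dipoles}
Collisions of dipoles were observed in stratified fluids in \cite{VF}. For two coaxial pairs of point vortices, explicit criteria separate escape from leapfrogging \cite{MB}. Solutions of the Euler equations made of two receding dipoles are studied in \cite{DDMP,CJY}. Filaments behind suitably perturbed Lamb dipoles are constructed in \cite{CJ}. The wake in Theorems \ref{T1} and \ref{T2} is created by the interaction itself.

\subsubsection{Dispersive equations}
Martel--Merle \cite{MM} proved that the collision of two solitons of very different sizes for the quartic KdV equation is almost elastic but inelastic; see \cite{MMM} for the BBM equation. Theorem \ref{T1} is a statement of this type. Those proofs construct accurate approximate solutions. Here the residue is a filament issuing from a hyperbolic stagnation point, and we use no approximate solution.

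\subsection{The idea of the proof: monotonicity and shedding}

We measure the deformation of each dipole by the Lyapunov functional of Li--Song--Zhou \cite{LSZ}, a quantitative form of the variational principle in \cite{ACJ}. Under an external strain, the derivative of this functional vanishes at the Lamb dipole, a cancellation also used in \cite{Min}. The deformation is therefore bounded by the time integral of the strain. For the fast dipole this integral is $O(\eta)$, even inside the slow one.

Over infinite time one must also control the debris that passes from one dipole to the other. As in \cite{MMT,AJY}, we separate the dipoles by a moving border. With a piecewise linear cut-off and a symmetrization in three points, we show that all interactions involving the border region are dominated by the flux of impulse across it (Section \ref{S3}). The constants do not depend on the ratios $\e$ and $\eta$.

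During the approach the rear dipole loses impulse (Section \ref{S4}). We show that the region of fluid trapped by it then shrinks on average, while the area occupied by its vorticity cannot. A virial function with a logarithmic singularity on the axis turns this into a lower bound for the wake (Section \ref{S5}). Section \ref{S6} treats the passage itself and the subsequent evolution.

\section{Estimates near a single dipole}\label{S2}

We collect estimates for the normalized dipole $\omega_L$. They apply to $\omega^{a,W}$ in the \emph{units of that dipole}, that is, after replacing $\zeta$ by $(a/W)\zeta(at/W,ax)$. This divides lengths by $a$, velocities and $L^2$ norms of vorticity by $W$, and impulses by $a^2W$. The constants in Sections \ref{S2} and \ref{S3} are absolute.

\subsection{The Green function}

With $\bar y=(y_1,-y_2)$, the kernel $G(x,y)=\frac1{2\pi}\log\frac{|x-\bar y|}{|x-y|}$ satisfies
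\begin{gather}
\frac{x_2y_2}{\pi|x-\bar y|^2}\le G\le\frac{x_2}{\pi|x-y|},\qquad G\lesssim y_2+\log_+\frac1{|x-y|},\label{G0}\\
\partial_{x_1}G=\frac{2x_2y_2(y_1-x_1)}{\pi|x-y|^2|x-\bar y|^2},\qquad|\nabla_x^nG|\lesssim\frac{y_2}{|x-y|^n|x-\bar y|}\quad(n=1,2).\label{G1}
\end{gather}
We also have
\begin{equation}\label{M}
|u[f](x)|+\frac{|Gf(x)|}{x_2}\le M[f](x):=\int\frac{|f(y)|}{|x-y|}dy\lesssim\|f\|_1^{1/2}\|f\|_\infty^{1/2}.
\end{equation}
We shall use the sharp energy inequality of Abe--Choi--Jeong \cite{ACJ}, valid for $f$ of any sign:
\begin{equation}\label{EI}
E[f]=\tfrac12\|u[f]\|_2^2\le\frac1{k\sqrt\pi}\|f\|_2\|x_2f\|_1 .
\end{equation}

\begin{prop}\label{pair}
Let $x,y\in\Rp$. Suppose that $|\nabla\varphi(x)-\nabla\varphi(y)|\le\gamma|x-y|+\gamma'$, $|\partial_1\varphi(x)|\le\gamma x_2+\gamma'$ and $|\partial_1\varphi(y)|\le\gamma y_2+\gamma'$. Then
\[
\mathcal K_\varphi(x,y):=\nabla_x^\perp G\cdot\nabla\varphi(x)+\nabla^\perp_yG\cdot\nabla\varphi(y)\quad\text{satisfies}\quad|\mathcal K_\varphi|\lesssim\frac{\gamma x_2y_2}{|x-\bar y|^2}+\frac{\gamma'}{|x-y|}.
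\]
\end{prop}

\begin{proof}
We may assume $x_2\le y_2$. Since $(\partial_{x_2}+\partial_{y_2})G=(x_2+y_2)/(\pi|x-\bar y|^2)$,
\[
\mathcal K_\varphi=\frac{x_2+y_2}{\pi|x-\bar y|^2}\partial_1\varphi(x)+\partial_{y_2}G\,(\partial_1\varphi(y)-\partial_1\varphi(x))-\partial_{x_1}G\,(\partial_2\varphi(x)-\partial_2\varphi(y)).
\]
Apply \eqref{G1}. In the middle term use $|\partial_1\varphi(y)-\partial_1\varphi(x)|\le2\gamma\min\{|x-y|,y_2\}+2\gamma'$ and $\min\{|x-y|,y_2\}\lesssim|x-y|y_2/|x-\bar y|$.
\end{proof}

\subsection{The Lyapunov functional}

For $f\ge0$ and a center $q\in\R$, set $w=\tau_{-q}f-\omega_L$ and
\[
\delta[f]^2=\|w\|_2^2+\int\Psi_-w\,dx,\qquad F[f]=\frac{Z[f]}{2k^2}+P[f]-E[f]-\frac\pi2 .
\]
Note that $w\ge0$ outside $D$, where $\Psi_-=x_2(1-r^{-2})$. If $\delta=\delta[f]\le1$, splitting at $r=1+\delta^{2/3}$ and using \eqref{EI} gives
\begin{equation}\label{ext}
\int_{D^c}x_2w\lesssim\delta^{4/3},\qquad\|u[w1_{D^c}]\|_2\lesssim\delta^{7/6},\qquad\|x_2w\|_1+\|u[w]\|_2\lesssim\delta .
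\end{equation}
From $G\omega_L=\Psi+x_2$ we obtain
\begin{equation}\label{Fexp}
F[f]=\int\Psi_-w\,dx+\frac12Q(w),\qquad Q(w)=k^{-2}\|w\|_2^2-\la w,Gw\ra .
\end{equation}
Fix $Y\in C_c^\infty(D)$, odd in $x_1$, with $\la\omega_L,\partial_1Y\ra=1$. The next proposition is proved in Appendix \ref{AppA}.

\begin{prop}\label{spec}
Let $w=\sum_{n\ge1}w_n(r)\sin n\theta\in L^2(D)$, and let $w_{\ge3}$ be the sum over $n\ge3$. Then
\begin{itemize}
\item[(i)] $Q(w)\ge c\|w\|_2^2-C\la w,x_2\ra^2-C\la w,Y\ra^2$;
\item[(ii)] $Q(w)\ge0.03\|w_{\ge3}\|_2^2$ if $\la w,\omega_L\ra=0$.
\end{itemize}
\end{prop}

We deduce a version of the coercivity estimate of \cite{LSZ}.

\begin{lem}\label{coer}
There is $\delta_0>0$ such that $\delta[f]\le\delta_0$ implies $|F[f]|\lesssim\delta[f]^2$ and
\[
c\,\delta[f]^2\le F[f]+C(P[f]-\pi)^2+C\la f,\tau_qY\ra^2 .
\]
\end{lem}

\begin{proof}
By \eqref{ext}, $Q(w)=Q(w1_D)+k^{-2}\|w1_{D^c}\|_2^2+O(\delta^{13/6})$ and $\la w1_D,x_2\ra=P[f]-\pi+O(\delta^{4/3})$. Insert these in \eqref{Fexp} and use Proposition \ref{spec} (i) and $\la\omega_L,Y\ra=0$.
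\end{proof}

\subsection{External strain and the center}

If $f$ is transported by $u[f]+\nabla^\perp\varphi$, then
\begin{equation}\label{dF}
\frac d{dt}F[f]=N[f,\varphi]:=\int f\,(u[f]-e_1)\cdot\nabla\varphi\,dx,\qquad\frac d{dt}P[f]=-\int f\,\partial_1\varphi\,dx .
\end{equation}

\begin{lem}\label{strain}
Let $\delta[f]\le1$. Let $\Omega$ be $\Rp$ or a quadrant $\Rp\cap\{\pm x_1\ge X\}$, and suppose that $f$ and $\tau_q\omega_L$ vanish outside $\Omega$. Let $\varphi\in C^1(\overline\Omega)$ vanish on $\{x_2=0\}$. Assume either that $|\nabla^2\varphi|\le\gamma$ in $\Omega$, or that $f$ is a rearrangement of $\omega_L$ and $|\nabla\varphi(x)-\nabla\varphi(y)|\le\gamma(1+|x-y|)$ in $\Omega$. Then
\[
|N[f,\varphi]|\lesssim\gamma\,\delta[f],\qquad\Big|\int f\,\partial_1\varphi\Big|\lesssim\gamma .
\]
\end{lem}

\begin{proof}
Take $q=0$. Since $\omega_L$ is a traveling wave, $N[\omega_L,\varphi]=0$. Hence
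\[
N[f,\varphi]=\frac12\iint\mathcal K_\varphi(x,y)\,w(x)(f+\omega_L)(y)\,dxdy-\int w\,\partial_1\varphi\,dx .
\]
In the first case $|\partial_1\varphi|\le\gamma x_2$, and $|\mathcal K_\varphi|\lesssim\gamma G$ by Proposition \ref{pair} and \eqref{G0}. By \eqref{EI} and \eqref{ext}, $\la|w|,G(f+\omega_L)\ra\lesssim\delta[f]$, and both bounds follow. In the second case the additional terms in $N$ are at most $C\gamma\|w\|_1(1+\|M[f+\omega_L]\|_\infty)$, and $\|w\|_1\lesssim\|w\|_2$ because $|\{w\ne0\}|\le\pi$. The additional term in the second bound is $\gamma\|f\|_1$.
\end{proof}

Now let $f$ be a rearrangement of $\omega_L$ transported by $u[f]+\nabla^\perp\varphi$. We define its \emph{center} by $\la f,\tau_qY\ra=0$, and set $\rho=\|w\|_{L^2(D)}$.

\begin{lem}\label{center}
Decrease $\delta_0$ if necessary. As long as $\rho\le\delta_0$, the center continues as a $C^1$ function of time, and
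\begin{gather*}
\|w\|_1\lesssim\rho,\qquad|\dot q-1|\lesssim\rho+\|\nabla\varphi\|_{L^1(D+qe_1)},\\
M[f](x)\lesssim\rho^{1/2}+(1+|x-qe_1|)^{-1},\qquad|u[f](x)|\le C\rho^{1/2}+|x-qe_1|^{-2}\quad\text{if }|x-qe_1|\ge1 .
\end{gather*}
\end{lem}

\begin{proof}
Since $\int w=0$ and $w\ge0$ outside $D$, $\|w\|_1=2\|w_-\|_1\lesssim\rho$. The pointwise bounds follow from \eqref{M}. We have $\la f,\tau_q\partial_1Y\ra=1+O(\rho)$, so the implicit function theorem applies. Differentiating the constraint gives
\[
(\dot q-1)\la f,\tau_q\partial_1Y\ra=\int w\,\nabla^\perp\Psi\cdot\nabla Y+\int(\omega_L+w)\,(u[w]+\tau_{-q}\nabla^\perp\varphi)\cdot\nabla Y .
\]
Finally, $\|u[w]\|_{L^1(D)}\lesssim\|w\|_1$.
\end{proof}

\section{The monotonicity formula}\label{S3}

We show that the front dipole is affected by what lies behind it only through the integrated strain, and that the same quantity bounds the flux of vorticity to the rear.

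\subsection{Interactions across a strip}

Let $\zeta$ be a solution. Let $X_-(t)<X_+(t)$ be affine functions with slopes at least $v>0$. Set $\ell=X_+-X_-$ and $\Sigma=\{X_-<x_1<X_+\}$. Let $\chi$ be $0$ to the left of $\Sigma$, $1$ to the right, and affine in $x_1$ on $\Sigma$. Write $\zeta_l,\zeta_m,\zeta_r$ for the restrictions of $\zeta$ to the left of $\Sigma$, to $\Sigma$, and to the right of $\Sigma$. We set
\[
f_+=\chi\zeta,\qquad f_-=(1-\chi)\zeta,\qquad m=\sup_\Sigma M[\zeta],\qquad m_*=\sup_{\Rp}M[\zeta].
\]
Then $\partial_tf_\pm+u\cdot\nabla f_\pm=\mp\sigma$, where
\begin{equation}\label{sigma}
\sigma=-(\partial_t\chi+u\cdot\nabla\chi)\zeta\ge(v-m)\zeta_m/\ell .
\end{equation}

\begin{prop}\label{tri}
We have
\begin{align}
\int f_+\partial_1Gf_-&=\int\zeta_r\,\partial_1G\zeta_l+O\big(mP[\zeta_m]/\ell\big),\label{bil}\\
\int f_+u[f_+]\cdot\nabla Gf_-&=\int\zeta_r\,u[\zeta_r]\cdot\nabla G\zeta_l+O\big(mm_*P[\zeta_m]/\ell\big).\label{tril}
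\end{align}
The same holds with $(f_+,\zeta_r)$ and $(f_-,\zeta_l)$ interchanged.
\end{prop}

\begin{proof}
The left side of \eqref{bil} is $\frac12\iint(\chi(x)-\chi(y))\partial_{x_1}G\,\zeta(x)\zeta(y)$. The pairs with both points outside $\Sigma$ give the main term. The kernel is $O(G/\ell)$ by \eqref{G0} and \eqref{G1}. So the other pairs contribute at most $C\ell^{-1}\int\zeta_mG\zeta\lesssim mP[\zeta_m]/\ell$.

For \eqref{tril}, let $\mathcal T(x;y,z)=\nabla_x^\perp G(x,y)\cdot\nabla_xG(x,z)$ and
\[
A_z=\mathcal T(x;y,z)+\mathcal T(y;x,z)=\mathcal K_{G(\cdot,z)}(x,y),
\]
and define $A_x,A_y$ cyclically. Since $\mathcal T$ is antisymmetric in its last two arguments, $A_x+A_y+A_z=0$. We may replace $Gf_-$ by $G\zeta$ on the left side of \eqref{tril}, which then equals
\[
\frac16\iiint\mathcal S\,\zeta(x)\zeta(y)\zeta(z),\qquad\mathcal S=\chi(x)\chi(y)A_z+\chi(y)\chi(z)A_x+\chi(z)\chi(x)A_y .
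\]
Let $r$ and $R$ be the shortest and the longest side of the triangle $xyz$, and let $h=\min\{x_2,y_2,z_2\}$. We claim that
\begin{equation}\label{Sbound}
|\mathcal S|\lesssim\frac h{\ell\,rR}.
\end{equation}
By symmetry assume $r=|x-y|$. Subtracting $\chi(z)\chi(x)(A_x+A_y+A_z)$ gives $\ell|\mathcal S|\le R|A_z|+r|A_x|$. By \eqref{G1}, the quantity $|x-y||\nabla_xG|$ is bounded by $C\min\{1,y_2/|x-y|\}$, and $|x-y||\partial_{x_1}G|\lesssim x_2/|x-y|$. Each product in $\mathcal T$ contains one horizontal derivative. Hence $|\mathcal T|\lesssim h/(r^2R)$ for every order of the arguments. This bounds $r|A_x|$, and also $R|A_z|$ when $R\le8r$. If $R>8r$, the segment $[x,y]$ is at distance at least $R/2$ from $z$. Proposition \ref{pair} then applies to $G(\cdot,z)$ with $\gamma=C\min\{z_2,R\}/R^3$ and $\gamma'=0$. It gives
\[
|A_z|\lesssim\frac{\min\{z_2,R\}}{R^3}\min\Big\{1,\frac{x_2}r,\frac{y_2}r\Big\}\le\frac h{rR^2},
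\]
and \eqref{Sbound} follows.

The triples outside $\Sigma$ give the main term of \eqref{tril}. For the others we relabel so that $x\in\Sigma$, and integrate
\[
\frac h{rR}\le\frac{x_2}{|x-y||x-z|}+\frac{x_2}{|x-y||y-z|}
\]
in $z$, $y$ and $x$. The result is at most $2mm_*P[\zeta_m]$. For the last assertion, replace $\chi$ by $1-\chi$.
\end{proof}

\subsection{The front and the rear dipole}

Consider a time interval $[t',t'']$, dipole parameters $(a_\pm,W_\pm)$, and centers $q_+\ge X_++a_+$ and $q_-\le X_--a_-$. Let $\delta_\pm=\delta[f_\pm]$ and $n_\pm=|\la f_\pm,\tau_{q_\pm}Y\ra|$, each computed in the units of the corresponding dipole. Define the scale invariant quantities
\[
p_+=\int_{t'}^t\frac{P[\zeta_l]}{\ell^3}ds,\qquad p_-=\int_{t'}^t\frac{P[\zeta_r]}{\ell^3}ds,\qquad\Phi_\pm=\int_{t'}^t\!\!\int\sigma\Big(\frac{x_2}{a_\pm^2W_\pm}+\frac\zeta{W_\pm^2}\Big)dxds .
\]

\begin{lem}\label{mono}
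There is an absolute constant $\bar\delta\in(0,\delta_0]$ such that the following holds. Suppose that $v\ge W_+/4$ and that
\[
\frac m{W_+},\quad\frac{mm_*}{W_+v},\quad\delta_+,\quad p_+,\quad\frac{\|\zeta_m(t')\|_2}{W_+}
\]
are at most $\bar\delta$ on $[t',t'']$. Then $\sigma\ge v\zeta_m/(2\ell)$, and for $t\in[t',t'']$,
\begin{equation}\label{front}
\delta_+^2+\Phi_+\lesssim\delta_+(t')^2+W_+^{-2}\|\zeta_m(t')\|_2^2+p_+^2+\sup_{[t',t]}n_+^2 .
\end{equation}
No rear dipole is needed for this estimate. If moreover $W_-\ge W_+$ and $\delta_-\le\bar\delta$ on $[t',t'']$, then
\begin{equation}\label{rear}
\delta_-^2\lesssim\delta_-(t')^2+p_-^2+\Phi_-+\Phi_-^2+\sup_{[t',t]}n_-^2 .
\end{equation}
\end{lem}

\begin{proof}
The bound on $\sigma$ follows from \eqref{sigma}. We use the units of the front dipole. Let $\mathcal F$ be $F[f_+]$ with $Z[f_+]$ replaced by $\int\chi\zeta^2$. Then $0\le\mathcal F-F[f_+]\le\|\zeta_m\|_2^2$, and
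\[
\dot{\mathcal F}=-\int\sigma\Big(\frac\zeta{2k^2}+x_2-Gf_+\Big)+N[f_+,Gf_-],\qquad\frac d{dt}P[f_+]=-\int\sigma x_2-\int f_+\partial_1Gf_- .
\]
On $\Sigma$ we have $Gf_+\le mx_2$. The errors in Proposition \ref{tri} are at most $C\bar\delta\int\sigma x_2$. To the right of $\Sigma$, $|\nabla^2G\zeta_l|\lesssim P[\zeta_l]/\ell^3=\dot p_+$. Also $\delta[\zeta_r]\le\delta_+$. Lemma \ref{strain} therefore gives
\[
\dot{\mathcal F}+c\,\dot\Phi_+\le C\delta_+\dot p_+,\qquad\Big|\frac d{dt}P[f_+]\Big|\lesssim\dot\Phi_++\dot p_+ .
\]
Integrating the first inequality and using $|F[f_+]|\lesssim\bar\delta^2$, we find $\Phi_+\lesssim\bar\delta^2$. By Lemma \ref{coer},
\[
\delta_+^2+\Phi_+\lesssim\delta_+(t')^2+\|\zeta_m(t')\|_2^2+p_+\sup_{[t',t]}\delta_++\Phi_+^2+p_+^2+n_+^2 .
\]
We absorb $\Phi_+^2$, take the supremum in time, and obtain \eqref{front}.

For $f_-$ the flux terms have the opposite sign. Since $W_-\ge W_+$, we have $m+mm_*/W_-\lesssim v$, so the errors of Proposition \ref{tri} are $O(\dot\Phi_-)$ in the units of the rear dipole. Thus $\frac d{dt}F[f_-]\le C(\dot\Phi_-+\delta_-\dot p_-)$ and $|\frac d{dt}P[f_-]|\lesssim\dot\Phi_-+\dot p_-$ in these units. Lemma \ref{coer} gives \eqref{rear} in the same way.
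\end{proof}

For a collision solution, $\zeta\zeta_j=\zeta_j^2$. When $\sigma\ge0$ we therefore also have
\begin{equation}\label{Zflux}
\frac d{dt}\int(1-\chi)\zeta_j^2=\int\sigma\zeta_j\le W_+^2\,\dot\Phi_+ .
\end{equation}

\section{The approach}\label{S4}

From now on we assume
\begin{equation}\label{K}
\e\le K\eta,\qquad\eta\le1-1/K,
\end{equation}
and constants depend only on $K$. \emph{Any} two dipoles with $W_1>W_2$ satisfy \eqref{K} for some $K$, so the results of this and the next section serve both theorems.

Unless stated otherwise we use the units of the slow dipole: $a_2=W_2=1$, $a_1=\e$ and $W_1=V:=1/\eta$. Then $\|\zeta_1\|_1\sim\e V\lesssim1$ and $P[\omega_1]=\pi\e^2V\lesssim\e$. We write $q_j$ for the center of $\zeta_j$, and $\delta_j[\cdot]$ for $\delta[\cdot]$ with center $q_j$ in the units of $\omega_j$. For $t<0$ we set
\[
d=d(t)=V|t|,\qquad X_-=\frac{2V+1}3\,t,\qquad X_+=\frac{V+2}3\,t .
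\]
Thus $\ell\sim d$ and $v=(V+2)/3$. The front dipole is $\omega_2$.

\begin{lem}\label{appr}
There is $d_0$ such that a collision solution with $d(t_0)\ge d_0$ satisfies, for $t_0\le t\le t_1:=-d_0\eta$,
\begin{gather}
\delta_2[f_+]+\|(1-\chi)\zeta_2\|_2\lesssim\e^2/d^2,\qquad\delta_1[f_-]+\delta_1[\zeta_1]\lesssim\eta/d^2,\label{A1}\\
|\dot q_1-V|\lesssim d^{-2},\quad|q_1-Vt|\lesssim\eta/d,\qquad|\dot q_2-1|\lesssim\e^2V/d^2,\quad|q_2-t|\lesssim\e^2/d,\label{A2}\\
\zeta_j=0\ \text{ for }x_1>q_j+2a_j,\qquad|u|\le V/2<\dot q_1\ \text{ for }x_1\le q_1-3\e.\label{A3}
\end{gather}
If in addition $d(t)\le d(t_0)/2$, then
\begin{equation}\label{loss}
P[\zeta_1]\le P[\zeta_l]\le P[f_-]\le(1-c\eta/d^2)P[\omega_1].
\end{equation}
\end{lem}

\begin{proof}
We use a continuity argument under the hypotheses
\[
\delta_2[f_+],\ \delta_1[f_-],\ \delta_1[\zeta_1],\ \|\zeta_2-\tau_{q_2}\omega_2\|_2\le\delta_*,\qquad|q_j-W_jt|\le1,
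\]
choosing first $\delta_*$ small and then $d_0$ large. They hold near $t_0$; for $t_0=-\infty$ see Proposition \ref{label}.

By Lemma \ref{center}, $|\dot q_1-V|\lesssim V(\delta_*^{1/2}+1/d)$, and $|u|\le V/4+CV(\delta_*^{1/2}+1/d)$ on $\{x_1\le X_-,\ |x-q_1e_1|\ge2\e\}$. So no particle crosses the line $x_1=q_1+2\e$ from the left. This gives the assertions of \eqref{A3} on the fast dipole. Hence $M[\zeta_1]\lesssim1/d$ for $x_1\ge X_-$, and the same argument applies to the line $x_1=q_2+2$. Moreover,
\[
m\lesssim\delta_*^{1/2}+1/d,\qquad m_*\lesssim V,\qquad f_+=\chi\zeta_2,\qquad f_-=\zeta_1+(1-\chi)\zeta_2 .
\]

We apply Lemma \ref{mono} with $t'=t_0$, or let $t'\to-\infty$. In both cases the initial terms vanish. Since $P[\zeta_l]\lesssim\e^2V$ and $P[\zeta_r]\lesssim1$, we have $p_+\lesssim\e^2/d^2$ and $p_-\lesssim\eta/d^2$. Also $n_+=0$. By \eqref{front} and \eqref{Zflux},
\[
\delta_2[f_+]^2+\Phi_++\|(1-\chi)\zeta_2\|_2^2\lesssim\e^4/d^4 .
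\]
It follows that $n_-\lesssim\eta\e^2/d^2$ and $\Phi_-\le(\eta\e^{-2}+\eta^2)\Phi_+\lesssim\eta^2/d^4$. Now \eqref{rear} and $\delta_1[\zeta_1]\lesssim\delta_1[f_-]+\eta\|(1-\chi)\zeta_2\|_2$ give \eqref{A1}.

By \eqref{G1}, $|u[\zeta_1]|\lesssim\e^2V/d^2$ on the core of the slow dipole, and $|u[\zeta_m+\zeta_r]|\lesssim d^{-2}$ on the core of the fast one. The remaining part of $\zeta_2$ is $\zeta_l-\zeta_1$. By \eqref{ext} and \eqref{A1}, its velocity is $O(\eta/d^2)$ in $L^2$ in the units of the fast dipole. Lemma \ref{center} and an integration in time give \eqref{A2}. For large $d_0$ this improves all the hypotheses.

Finally, by \eqref{bil},
\[
\frac d{dt}P[f_-]\le C\dot\Phi_+-\int\zeta_l\,\partial_1G\zeta_r .
\]
The kernel of the last integral is positive by \eqref{G1}. Keeping only the two cores, we bound the integral below by $c\e^2V/d^3$. Hence
\[
P[f_-]-P[\omega_1]\le C\e^4d^{-4}-c\e^2\big(d^{-2}-d(t_0)^{-2}\big),
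\]
which gives \eqref{loss} for large $d_0$.
\end{proof}

\section{The wake}\label{S5}

We convert the loss of impulse \eqref{loss} into a loss of area, and deduce Theorem \ref{T2}.

\begin{lem}\label{wake}
Increase $d_0$ if necessary. If $d_0\le s\le d(t_0)/4$ and $s<\infty$, there is a time $t<0$ with $s\le d(t)\le2s$ at which $|\mathcal W(t)|\ge c\eta\e^2/s^2$.
\end{lem}

In the proof we use the units of the fast dipole and the frame moving with $q_1$. Let $I$ be the time interval in the statement, and let $\operatorname{avg}$ denote the average over $I$. Set $p=c_1\eta/s^2$, $w=\zeta_l-\omega_L$ and $\varphi=G(\zeta_m+\zeta_r)$. The vorticity $\zeta_m+\zeta_r$ has impulse $O(\eta/\e^2)$ and lies at distance $\gtrsim s/\e$ from $\{x_1\le3\}$. For a suitable $c_1>0$, Lemma \ref{appr}, \eqref{G1} and \eqref{K} give on $I$
\begin{equation}\label{W1}
\begin{gathered}
\delta[\zeta_l]+\delta[\zeta_1]+|\dot q_1-1|\lesssim p,\qquad\int_Dx_2w\le-p,\qquad|I|=s/\e\gtrsim p^{-1/2},\\
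|\nabla\varphi|\lesssim p,\qquad|\nabla^2\varphi|\lesssim p^{3/2}\qquad\text{on }\{x_1\le3\}.
\end{gathered}
\end{equation}
The stream function in this frame is $\Psi+\phi$, where $\phi=Gw+\varphi-(\dot q_1-1)x_2$. With $\beta=\dot q_1-1-\partial_2\varphi(0)=O(p)$,
\begin{equation}\label{W2}
\phi=Gw-\beta x_2+O(p^{3/2}x_2)\qquad\text{on }\overline D .
\end{equation}
Below, $o(p)$ refers to $p\to0$, uniformly over all solutions and parameters satisfying \eqref{K}. Large $d_0$ makes $p$ small.

\subsection{The area of the trapped region}

Formally, the region enclosed by the streamline $\Psi+\phi=0$ has area $|D|+\mathcal J/2$, where
\[
\mathcal J(t)=\int_0^\pi\frac{\phi(t,\cos\theta,\sin\theta)}{\sin\theta}\,d\theta .
\]

\begin{prop}\label{area}
$\operatorname{avg}\mathcal J\le-\frac34p+o(p)$.
\end{prop}

\begin{proof}
Take any sequence of solutions, parameters and intervals with $p\to0$. Along a subsequence, $p^{-1}\operatorname{avg}(w1_D)\rightharpoonup\bar w$ in $L^2(D)$ and $p^{-1}\operatorname{avg}\beta\to\bar\beta$. By \eqref{ext} and \eqref{W2}, $p^{-1}\operatorname{avg}\phi\to\bar\phi=G\bar w-\bar\beta x_2$ in $L^2(D)$. By \eqref{W1}, $\mu:=-\la\bar w,x_2\ra\ge1$.

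For $\xi\in C_c^\infty(D)$ we have $\frac d{dt}\la w,\xi\ra=\int(\omega_L+w)\nabla^\perp(\Psi+\phi)\cdot\nabla\xi$. We average, divide by $p$, and pass to the limit. The left side tends to zero since $|I|\to\infty$, and so does the quadratic term. Using $\omega_L=k^2\Psi$ in $D$, we obtain
\[
\int_D(\bar w-k^2\bar\phi)\,\nabla^\perp\Psi\cdot\nabla\xi=0 .
\]
The function $b$ has a single critical point in $(0,1)$, so the level sets $\{\Psi=\text{const}\}$ below the maximum are regular closed curves in $D$. Hence $\bar w-k^2\bar\phi$ is a function of $\Psi$.

Next let $h(0)=0$ and $h'\in C_c^\infty(0,\infty)$. The function $\zeta_l-\zeta_1$ vanishes where $\zeta_1>0$, and its $L^2$ norm is $O(p)$. Thus $\int h(\zeta_l)=\int h(\omega_L)+O(p^2)$, and Taylor's formula gives $\la h'(\omega_L),w\ra=O(p^2)$. By density, $\bar w$ is orthogonal to all functions of $\Psi$ in $L^2(D)$. In particular it is orthogonal to $\omega_L$ and to $\bar w-k^2\bar\phi$. The latter relation reads
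\begin{equation}\label{Qb}
Q(\bar w)=\bar\beta\mu .
\end{equation}

For $x=(\cos\theta',\sin\theta')$ and $y=r(\cos\theta,\sin\theta)$, we have $G=\frac1\pi\sum_{n\ge1}n^{-1}\varrho^n\sin n\theta\sin n\theta'$ with $\varrho=\min\{r,1/r\}$. Therefore
\[
\mathcal J=\int wH\,dx-\pi\beta+O(p^{3/2}),\qquad H=\sum_{n\text{ odd}}\frac{\varrho^n\sin n\theta}n=\operatorname{Im}\operatorname{artanh}(\varrho e^{i\theta}).
\]
The function $H$ is bounded, and $H\lesssim x_2$ for $r\ge2$. Since $\|w\|_2\lesssim p$, $\int\Psi_-w\lesssim p^2$ and $\Psi_->0$ for $r>1$, the exterior of $D$ contributes $o(p)$. In $D$ we have $H=x_2+H_{\ge3}$, where
\[
\|H_{\ge3}\|_{L^2(D)}^2\le\frac\pi4\sum_{n\ge3}\frac1{(n-1)n(n+1)}=\frac\pi{48}<0.03\,\pi .
\]
Proposition \ref{spec} (ii) gives $\la\bar w,H_{\ge3}\ra^2\le\pi Q(\bar w)$. By \eqref{Qb},
\[
\lim\frac{\operatorname{avg}\mathcal J}p\le-\mu+\sqrt{\pi Q(\bar w)}-\frac{\pi Q(\bar w)}\mu\le-\frac34\mu\le-\frac34 .\qedhere
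\]
\end{proof}

\subsection{The virial function}

We set
\[
\Theta_0=\min\{r,1\}\Big(\log\tan\frac\theta2+2b(r)\cos\theta\Big),\qquad g=\nabla^\perp\Psi\cdot\nabla\Theta_0 .
\]

\begin{prop}\label{virial}
We have $g\ge2$ outside $D$. In $D$, the function $g$ is bounded above, and $g\le2$ outside a compact set $D_0\subset D$.
\end{prop}

\begin{proof}
The radial and angular components of $\nabla^\perp\Psi$ are $b\cos\theta/r$ and $-b'\sin\theta$. For $r>1$ this gives $g=b'(2b-1)/r=r^{-1}+r^{-3}+2(1-r^{-4})\ge2$. For $r<1$,
\[
g\le g_1(r)+\frac br\cos\theta\,\log\tan\frac\theta2,\qquad g_1=b'(2b-1)+\frac{2b^2}r,
\]
and the logarithmic term is non-positive. We have $g_1(0)=-b'(0)<0$. From $b'(1)=-2$ and $b''(1)=2$ we get $g_1(1)=2$ and $g_1'(1)=6$. Hence $g_1<2$ near both ends of $(0,1)$. On the remaining compact range of $r$, the logarithmic term tends uniformly to $-\infty$ as $\theta\to0$ or $\pi$.
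\end{proof}

Since $\omega_L\gtrsim(1-r)x_2$ in $D$, the set $\{0<\omega_L<\lambda\}$ has area $O(\lambda|\log\lambda|)$ for small $\lambda$. So for every rearrangement $f$ of $\omega_L$,
\begin{equation}\label{rearr}
\|f\|_{L^2(B)}\gtrsim\frac{|B|^{3/2}}{\log(2+1/|B|)}\qquad\text{if }B\subset\{f>0\}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{wake}]
The set $A(t)=\{\zeta_1>0\}$ is transported, has area $|D|$, and lies in $\{x_1\le2\}$. Let $\Delta$ be the symmetric difference of $A$ and $D$. Since $\|\omega_L\|_{L^2(D\setminus A)}\lesssim p$, we have
\[
|\Delta|=2|D\setminus A|\lesssim p^{3/5},\qquad|D_0\setminus A|\lesssim p^2 ,
\]
by \eqref{rearr} and $\inf_{D_0}\omega_L>0$. Define $\Theta=\Theta_0$ for $|x_1|\le3$, and $\Theta=(1+p(x_1+3))_+\Theta_0(-3,x_2)$ for $x_1<-3$. Let $L=(1+\log_+(1/x_2))1_{\{-3-1/p<x_1<3\}}$. Then
\[
|\Theta|+|\partial_1\Theta|\lesssim L,\qquad|\partial_2\Theta|\lesssim1/x_2,\qquad\int_\Delta L^2\lesssim p^{3/5}|\log p|^2 .
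\]
The last bound follows by splitting at $x_2=p^2$. By \eqref{ext} and Hardy's inequality,
\[
\|\partial_2Gw\|_2+\|\partial_1Gw/x_2\|_2\lesssim p+\|\nabla^2Gw\|_2\lesssim p .
\]
With \eqref{W1}, this shows that $\partial_2\phi$ and $\partial_1\phi/x_2$ are $O(p)$ in $L^2+L^\infty$ on $\{x_1\le3\}$. Particles stay off the axis, and $\Theta$ is locally Lipschitz there. Integration of the chain rule along trajectories is thus justified, and gives
\begin{equation}\label{vir}
\frac d{dt}\int_A\Theta=\int_A\nabla^\perp\Psi\cdot\nabla\Theta+\int_A\nabla^\perp\phi\cdot\nabla\Theta .
\end{equation}

The average of the left side is $O(|I|^{-1}\sup_I\int_\Delta L)=o(p)$.

In the last integral we may replace $A$ by $D$, with an error $O(p(\|L\|_{L^2(\Delta)}+|\Delta|^{1/2}))=o(p)$. We then apply the divergence theorem. The axis does not contribute, because $\partial_1\phi$ is H\"older continuous and vanishes on it. Hence
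\[
\int_D\nabla^\perp\phi\cdot\nabla\Theta=\int_0^\pi\partial_\theta\phi\,\log\tan\frac\theta2\,d\theta=-\mathcal J .
\]

In the same way $\int_Dg=0$. For $x_1<-3$ we have $|\nabla^\perp\Psi\cdot\nabla\Theta|\lesssim1+pL$, because $|\partial_1\Psi|\lesssim x_2$. Using $|A\setminus D|=|D\setminus A|$ and Proposition \ref{virial}, we obtain
\[
\int_A\nabla^\perp\Psi\cdot\nabla\Theta=\int_{A\setminus D}(\nabla^\perp\Psi\cdot\nabla\Theta-2)+\int_{D\setminus A}(2-g)\ge-C|\mathcal W|-o(p).
\]
The average of \eqref{vir} and Proposition \ref{area} now give $C\operatorname{avg}|\mathcal W|\ge\frac34p-o(p)$. This is the assertion in the units of the fast dipole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Existence is Proposition \ref{exist}. Let $\zeta$ start at $-\infty$, and choose $K$ so that \eqref{K} holds. By Lemma \ref{wake} there are times $s_n\to-\infty$ with $|\mathcal W(s_n)|>0$. By \eqref{A3}, the particles of $\mathcal W(s_n)$ stay behind $q_1-3\e$ and have speed at most $V/2$ until $t_1$. At time $t_1$ they therefore lie in
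\[
\{x_1\le q_1(s_n)+V(t_1-s_n)/2\},
\]
and this bound tends to $-\infty$ by \eqref{A2}. So the support is unbounded to the left at time $t_1$. Since $u$ is bounded, the same is true at every time.

Suppose that \eqref{inel} fails for some $\kappa$. Since $\{\zeta>0\}$ has finite area, the mass in $\{x_1<\kappa t\}$ tends to zero. By \eqref{M}, $u\to0$ uniformly on $\{x_1\le\kappa t/2\}$. Hence no particle leaves this region after some time $T$. It contains positive enstrophy at time $T$, and we reach a contradiction.
\end{proof}

\section{The passage}\label{S6}

We prove Theorem \ref{T1}. Fix $d_0$ as in Lemmas \ref{appr} and \ref{wake}, assume $d(t_0)\ge4d_0$, and let $\eta$ be small. Lemma \ref{appr} gives \eqref{fast} and \eqref{slow} for $t\le t_1$. For $t\ge t_1$ we use a new strip, given in the units of the slow dipole by
\[
X_-=3+V(t-t_1)/4,\qquad X_+=4+V(t-t_1)/2 .
\]
By \eqref{A3}, all the vorticity lies to the left of it at time $t_1$. We set $t_2=(d_0+12)\eta$, so that $X_+(t_2)=Vt_2-2$.

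\subsection{Inside the slow dipole}

\begin{prop}\label{inside}
On $[t_1,t_2]$ we have $\delta_1[\zeta_1]\lesssim\eta$ and $|\dot q_1-V|\lesssim1$. At time $t_2$ we have $q_1>X_++1$ and $\delta_1[f_+]+\|\zeta_m\|_2/V\lesssim\eta$.
\end{prop}

\begin{proof}
We argue as long as $\delta_1[\zeta_1]\le\delta_0$, so that $\|u[\zeta_1]\|_2\lesssim\e V$. The function $w_2=\zeta_2-\tau_t\omega_2$ satisfies
\[
\partial_tw_2+u\cdot\nabla w_2=-(u[w_2]+u[\zeta_1])\cdot\nabla\tau_t\omega_2,\qquad\|w_2(t_1)\|_2\lesssim\e^2 .
\]
On the support of $\tau_t\omega_2$, the $L^2$ norm of $u[w_2]$ is at most $C(\|w_2\|_1+\|w_2\|_2)\lesssim\|w_2\|_2$. Since $\omega_2$ is Lipschitz and $t_2-t_1\lesssim\eta$, Gronwall's inequality gives $\|w_2\|_2\lesssim\e$.

We pass to the units of the fast dipole. The time interval has length $O(1/\e)$, and
\[
\|w_2\|_2+\|w_2\|_\infty+\|\zeta_2\|_\infty+\|\nabla^2G\omega_2\|_\infty\lesssim\e\eta,\qquad\|u[\zeta_2]\|_\infty\lesssim\eta .
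\]
Thus $\|\nabla^2Gw_2\|_4\lesssim\e\eta$ by the Calder\'on--Zygmund inequality, and Morrey's inequality gives
\begin{equation}\label{modulus}
|\nabla G\zeta_2(x)-\nabla G\zeta_2(y)|\lesssim\e\eta(1+|x-y|).
\end{equation}
By \eqref{dF} and Lemma \ref{strain}, $|P[\zeta_1]-\pi|\lesssim\eta$ and $F[\zeta_1]\lesssim\eta^2+\eta\sup\delta_1[\zeta_1]$. Lemma \ref{coer} yields $\delta_1[\zeta_1]\lesssim\eta$, which closes the argument. Lemma \ref{center} gives $|\dot q_1-1|\lesssim\eta$, and hence the claim on $q_1(t_2)$.

It remains to bound the slow vorticity dragged along by the fast dipole. In the frame moving with $q_1$, let
\[
B(t)=\int\chi\Psi_-\zeta_2,\qquad w_1=\zeta_1-\omega_L .
\]
Then $B(t_1)=0$. Since $\nabla^\perp\Psi\cdot\nabla\Psi_-=0$,
\[
\dot B=\int\frac{D\chi}{Dt}\,\Psi_-\zeta_2+\int\chi\zeta_2\,\big(u[w_1]+u[\zeta_2]-(\dot q_1-1)e_1\big)\cdot\nabla\Psi_- .
\]
The material derivative $D\chi/Dt$ is non-positive for $r\ge3$, where $|u|\le1/9+C\eta^{1/2}<1/4$. Elsewhere it is $O(\e)$. So the first term is at most $C\e^2\eta$.

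On the support of $\chi$ we have $\zeta_2=w_2$. Hence $\|\chi\zeta_2\|_2\lesssim\e\eta$, and $\|\chi\zeta_2\|_1\lesssim\eta$ because $|\{\zeta_2>0\}|\lesssim\e^{-2}$. We also know that $\|u[w_1]\|_2\lesssim\eta$, that $\nabla\Psi_-$ is bounded, and that $\partial_1\Psi_-\in L^2$. By \eqref{modulus}, the vertical component of $u[\zeta_2]$ is $O(\e\eta(1+\Psi_-))$. Altogether,
\[
\dot B\le C(\e^2\eta+\e\eta^2+\e\eta B),\qquad\text{so that}\qquad B(t_2)\lesssim\e\eta+\eta^2\lesssim\eta^2 .
\]
At time $t_2$, $\delta_1[f_+]^2+\|\zeta_m\|_2^2\lesssim\delta_1[\zeta_1]^2+\|\zeta_2\|_2^2+B\lesssim\eta^2$.
\end{proof}

\subsection{After the collision}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{The fast dipole.} We use its units, and apply Lemma \ref{mono} from $t'=t_2$ with $\omega_1$ as the front dipole and $v=1/4$. Assume $\delta_1[f_+]\le\delta_*$ and $q_1\ge X_++1/\e$, with $\delta_*$ small. At all times $\|\zeta_2\|_\infty\lesssim\e\eta$ and $\|\zeta_2\|_2+\|M[\zeta_2]\|_\infty\lesssim\eta$. So Lemma \ref{center} applies to $\zeta_1$ with $\rho\lesssim\delta_1[f_+]+\e\eta$, and
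\[
m\lesssim\delta_*^{1/2}+\eta,\qquad m_*\lesssim1,\qquad n_+\lesssim\e\eta .
\]
The total impulse is $O(\eta/\e^2)$, and $\ell\ge1/\e+(t-t_2)/4$. Hence $p_+\lesssim\eta$ for all time. By \eqref{front} and Proposition \ref{inside}, $\delta_1[f_+]^2+\Phi_+\lesssim\eta^2$. Then $|\dot q_1-1|\lesssim\eta$, while $\dot X_+=1/2$. Both assumptions are improved, so they hold for all $t\ge t_2$. By \eqref{Zflux}, $\|(1-\chi)\zeta_1\|_2\lesssim\eta$. Since $\zeta_1=f_+-\chi\zeta_2+(1-\chi)\zeta_1$, we obtain \eqref{fast}.

\emph{The slow dipole.} We use its units. By \eqref{fast}, $w_1=\zeta_1-\tau_{q_1}\omega_1$ satisfies $\|w_1\|_2\lesssim1$ and $\|w_1\|_1\lesssim\e$. The conservation laws give $P[\zeta]=P[\omega_1]+\pi$ and $E[\zeta]\ge E[\omega_1]+\pi$. Since $Z[\zeta_2]=\pi k^2$, we have $F[\zeta_2]=P[\zeta_2]-E[\zeta_2]$, which is non-negative by \eqref{EI}. Thus
\begin{align*}
F[\zeta_2]+P[\zeta_1]&\le P[\omega_1]+E[\zeta_1]-E[\omega_1]+\la\zeta_1,G\zeta_2\ra\\
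&=P[\omega_1]+\la\tau_{q_1}\omega_1,G\zeta_2\ra+\big\la w_1,\,G(\tau_{q_1}\omega_1+\tfrac12w_1+\zeta_2)\big\ra\lesssim\e .
\end{align*}
Here we used $G\zeta_2\lesssim x_2$, $\|G\omega_1\|_\infty\lesssim\e V$, and the bound $\|Gf\|_\infty\lesssim\|x_2f\|_1+\|f\|_2$ from \eqref{G0} for $f=w_1,\zeta_2$. In particular $|P[\zeta_2]-\pi|\lesssim\e$. With \eqref{A1}, this shows that $\delta_2[\zeta_2]$ is small at time $t_1$. Lemma \ref{coer} and continuity give $\delta_2[\zeta_2]^2\lesssim\e$ for all $t\ge t_1$.

Since $|u[\omega_1]|\lesssim\e^2V/(\e+|x|)^2$ and $\|w_1\|_1\lesssim\e$, the $L^1$ norm of $u[\zeta_1]$ on any translate of $D$ is $O(\e|\log\e|)$. Lemma \ref{center} completes the proof of \eqref{slow}. The bounds on $q_j(0)$ follow from \eqref{A2} and $|t_1|\lesssim\eta$.

\emph{The defect.} We return to the units of the fast dipole. Lemma \ref{wake} with $s=d_0$ gives $|\mathcal W|\ge c\eta$ at some negative time. By \eqref{fast} and Lemma \ref{center}, the line $x_1=q_1-3$ always moves faster than the fluid on it. Hence $|\mathcal W(t)|\ge c\eta$ at all later times.

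Fix $y_1,y_2\in\R$. If $|y_1-q_1|\le2$, let $U=\mathcal W(t)$. Otherwise let $U=D+q_1e_1$. In both cases $\tau_{y_1}\omega_1=0$ on $U$ and $|U|\le\pi/2$. By \eqref{rearr} in the first case and \eqref{fast} in the second, $\|\zeta\|_{L^2(U)}\gtrsim\eta^{3/2}/|\log\eta|$. On the other hand, $\|\tau_{y_2}\omega_2\|_{L^2(U)}\lesssim\e\eta\lesssim\eta^2$. This proves the lower bound in \eqref{defect}. The upper bound follows from (i).
\end{proof}

\appendix

\section{The quadratic form}\label{AppA}

The spectrum of $Q$ is also analyzed in \cite{LSZ}. We include the computation because Proposition \ref{area} needs an explicit constant.

\begin{proof}[Proof of Proposition \ref{spec}]
The operator $1_DG$ is compact and positive on $L^2(D)$, and it preserves each angular mode. Let $w$ be an eigenfunction in the mode $n$ with eigenvalue $\lambda^{-2}$. Then $Gw$ is a multiple of $J_n(\lambda r)\sin n\theta$ in $D$ and of $r^{-n}\sin n\theta$ outside. The $C^1$ matching at $r=1$ is $\lambda J_n'(\lambda)+nJ_n(\lambda)=\lambda J_{n-1}(\lambda)=0$.

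The first two zeros of $J_0$ are $2.40\cdots$ and $5.52\cdots$. The first positive zero of $J_{n-1}$ is $k$ for $n=2$, and exceeds $5.135$ for $n\ge3$. So on the first mode $Q$ has exactly one negative direction and no kernel. On the second mode $Q\ge0$, with kernel spanned by $\partial_1\omega_L$. On the higher modes $Q(w)\ge(k^{-2}-5.135^{-2})\|w\|_2^2\ge0.03\|w\|_2^2$.

Within the first mode, $Q$ is positive definite on the $Q$-orthogonal complement of any vector on which it is negative. We have $Q(\omega_L,w)=-\la x_2,w\ra$ and $Q(\omega_L)=-\pi$. Since $\la\partial_1\omega_L,Y\ra\ne0$, the form $Q$ is positive definite on $\{x_2,Y\}^\perp$. It is coercive there by compactness, and (i) follows.

For (ii), let $\Lambda=\omega_L+x\cdot\nabla\omega_L$, a nonzero element of the first mode. Then $G\Lambda=x\cdot\nabla\Psi-\Psi$. Hence $Q(\Lambda,w)=2k^{-2}\la\omega_L,w\ra$ and $Q(\Lambda)=0$. If a first mode $w$ with $\la w,\omega_L\ra=0$ had $Q(w)<0$, then $\Lambda$ would be a null vector in its $Q$-orthogonal complement, which is impossible. So the first two modes contribute non-negatively, and (ii) follows.
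\end{proof}

\section{Solutions starting at minus infinity}\label{AppB}

\begin{prop}\label{label}
Let $\zeta$ be a collision solution starting at $-\infty$. Then $\zeta=\zeta_1+\zeta_2$, where $\zeta_j$ is a transported rearrangement of $\omega_j$ and $\zeta_1\zeta_2=0$. For sufficiently negative $t$, $\zeta_j$ vanishes for $x_1>W_jt+3a_j/2$. With the strip of Section \ref{S4}, the quantities
\[
\|\zeta_j-\tau_{W_jt}\omega_j\|_2,\quad q_j-W_jt,\quad\delta_2[f_+],\quad\delta_1[f_-],\quad\delta_1[\zeta_1],\quad\|\zeta_m\|_2
\]
tend to zero as $t\to-\infty$.
\end{prop}

\begin{proof}
By \eqref{M}, $\|u-u[S]\|_\infty\to0$. So for $t\le t_*$, with $t_*$ sufficiently negative, no particle leaves the region $\Omega_j(t)=\{x_1\le W_jt+3a_j/2\}$. The mass outside $\Omega_2(t)$ is non-increasing and tends to zero at $-\infty$. It therefore vanishes.

Let $\zeta_1$ be the vorticity of the particles that lie in $\Omega_1(t)$ for all $t\le t_*$, and let $\zeta_2=\zeta-\zeta_1$. The sets of particles lying in $\Omega_1(t)$ decrease to this set as $t\to-\infty$. Hence $\|\zeta1_{\Omega_1}-\zeta_1\|_1\to0$, and so $\|\zeta_j-\tau_{W_jt}\omega_j\|_1\to0$. The distribution function of $\zeta_j$ is constant in time, and thus equals that of $\omega_j$. For sufficiently negative $t$, the equation defining $q_j$ has a unique root near $W_jt$, and $q_j-W_jt\to0$. The other limits follow from the boundedness of $\zeta$ and $\|(1+x_2)(\zeta-S)\|_1\to0$.
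\end{proof}

\begin{prop}\label{exist}
For all $a_1,a_2>0$ and $W_1>W_2>0$, there is a collision solution starting at $-\infty$.
\end{prop}

\begin{proof}
Let $\zeta^n$ start at $-n$. By \eqref{A1}, \eqref{A2}, \eqref{ext} and Lemma \ref{center},
\[
\|(1+x_2)(\zeta^n(t)-S(t))\|_1\le C/|t|\qquad(-n\le t\le t_1),
\]
with $C$ independent of $n$. The sequence is bounded in $L^1\cap L^\infty$ and has bounded impulse. By the equation, a subsequence converges weakly-$*$ in $L^\infty(\Rp)$, locally uniformly in time. The velocities converge locally uniformly. The limit is a non-negative Yudovich solution, and it inherits the displayed bound by lower semicontinuity.
\end{proof}

\end{document}
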